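\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Dev}{\operatorname{Dev}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Learning from Untrusted Batches: Optimal Error in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider learning a distribution on $n$ elements from $m$ batches of $k$ samples each. An $\eps$-fraction of the batches are added by an adversary, and the others come from distributions within distance $\eta$ of the target. Qiao and Valiant showed that the best possible $\ell_1$ error is $\Theta(\eta+\eps/\sqrt k)$, and asked whether it can be reached in polynomial time, even for $\eta=0$. The polynomial-time algorithms found since then all lose a factor of $\sqrt{\log(1/\eps)}$.

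We answer the question affirmatively. Our algorithm runs in time $\poly(n,m,k)$ and has error $O(\eta+\eps/\sqrt k+\sqrt{n/(mk)})$, which is optimal in all parameters up to a universal constant. It does not need to know $\eps$ or $\eta$. For piecewise polynomial distributions we obtain the optimal error from a number of batches that is optimal up to logarithmic factors. We also close the corresponding gap under local differential privacy.
\end{abstract}

\section{Introduction}

\subsection{Background}

Large data sets are often pooled from many sources, such as phones, sensors or hospitals. No single source has enough data to learn from, the sources differ slightly, and a few may be malicious. Qiao and Valiant \cite{QV18} proposed the following model of this situation. A \emph{batch from $u$} consists of $k$ independent samples from a distribution $u$ on $[n]$.

\begin{definition}\label{def:model}
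An \emph{$(\eps,\eta)$-corrupted set of $m$ batches from $p$} is generated as follows.
\begin{enumerate}
\item Distributions $p_1,\dots,p_{(1-\eps)m}$ with $\|p_i-p\|_1\le\eta$ are fixed, and one batch is drawn from each, independently.
\item An adversary inspects these batches, adds $\eps m$ arbitrary elements of $[n]^k$, and reorders the collection.
\end{enumerate}
\end{definition}

Pooling the samples can give error of order $\eps$. Qiao and Valiant discovered that the batch structure allows much better accuracy. With enough batches, the optimal error is
\[
\Theta\big(\eta+\eps/\sqrt k\big).
\]
They gave two algorithms that attain it. One takes time exponential in $n$. The other requires $\eta=0$ and takes $(nk)^{O(k)}$ time and samples. They asked whether the optimal error can be attained with time and samples polynomial in $n$, $k$ and $1/\eps$, even when $\eta=0$ \cite[Section 1.3]{QV18}.

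Later algorithms are much faster, but their error is
\begin{equation}\label{eq:old}
O\Big(\eta+\eps\sqrt{\log(1/\eps)}/\sqrt k\Big).
\end{equation}
Chen, Li and Moitra \cite{CLM20a} obtained \eqref{eq:old} in quasi-polynomial time. Jain and Orlitsky \cite{JO20a} obtained it in polynomial time from a number of batches linear in $n$. The same logarithm appears in the extensions to structured distributions \cite{CLM20b,JO20b,JO21} and to locally private data \cite{CS23}. Chen, Li and Moitra \cite{CLM20b}, working in the model of Definition~\ref{def:model}, considered it plausible that efficient algorithms cannot avoid it.

Most recently, Kamath, Majid, Moitra, Mouzakis and Ullman \cite{KMM26} obtained \eqref{eq:old} from a sum-of-squares program, and gave a matching statistical query lower bound. Their adversary is stronger than that of Definition~\ref{def:model}, since it \emph{replaces} clean batches. Their lower bound uses moment matching, as do those of \cite{DKS17,DKS22}, and such constructions rely on removing probability mass.\footnote{If adding an $\eps$-fraction of outliers to a distribution of variance $1$ moves its mean by $b\gg\eps$, then it raises the variance by $\Omega(b^2/\eps)$.} The question of Qiao and Valiant has remained open, and we settle it here.

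\subsection{Our Results and Techniques}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given an $(\eps,\eta)$-corrupted set of $m$ batches from $p$ with $\eps\le 2/5$, runs in time $\poly(n,m,k)$ and outputs a distribution $\widehat p$. For every $\delta\in(0,1)$, with probability at least $1-\delta$,
\[
\|\widehat p-p\|_1\le C\left(\eta+\frac{\eps}{\sqrt k}+\sqrt{\frac{n+\log(1/\delta)}{mk}}\right),
\]
where $C$ is a universal constant. The algorithm is not given $\eps$, $\eta$ or $\delta$.
\end{theorem}

Each term is necessary for every estimator, as long as it is below a constant. For the first two this is \cite[Theorem 1.2]{QV18}, and the third is the rate for $mk$ clean samples (see \cite{Can20}). In particular, $O(n/\eps^2)$ batches suffice for error $O(\eta+\eps/\sqrt k)$. The exponential-time algorithm of \cite{QV18} uses $O((n+k)/\eps^2)$.

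Our starting point is the work of Diakonikolas, Kamath, Kane, Li, Moitra and Stewart \cite{DKK18}, who removed the analogous logarithm for Gaussians with additive outliers. We take two ideas from it.
\begin{itemize}
\item \emph{Score points in many directions at once.} Outliers that are only added must inflate the second moment in order to move the mean. They can be exposed by one positive semidefinite quadratic form that covers all the inflated directions.
\item \emph{Let the current estimate supply the tail.} The improvement theorem of \cite[Section 5]{DKK18} truncates a statistic at a constant threshold and restores the missing tail by simulation from a weak estimate. The resulting bias is a small fraction of the current error, so the step can be iterated.
\end{itemize}
Their implementation is specific to Gaussians. It uses eigenvectors, Gaussian concentration and the chi-squared density, and it finishes with exhaustive search in a small subspace. In our problem the error is measured in $\ell_1$, and a histogram of $k\ll n$ samples is far from Gaussian. Moreover, accurate parameters do not give an accurate law for a batch. If $\|p-q\|_1=r$, then batches from $p$ and $q$ can be at total variation distance about $\min\{1,kr\}$, while the scale that matters to us is $\sqrt k\,r$.

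We merge the two ideas into one step that needs no exhaustive search. Let $q$ be the current estimate, let $X$ be the histogram of a batch, and let $Z=(X-q)/\sigma$ with $\sigma=\Theta(1/\sqrt k)$. Let $\rho$ be the error of $q$ in these units. We give each batch the weight
\[
w=\exp(-\gamma Z^TMZ),
\]
where $\gamma$ is a small constant and $M$ is positive semidefinite with diagonal at most $1$. We weight a set of batches simulated from $q$ in the same way, and move $q$ by the difference of the two weighted means.

These weights can remove a constant fraction of the clean mass, which is far more than a filter can afford. However, the simulation cancels most of the damage. Swapping the samples of a batch one at a time shows that the remaining bias is $O(\gamma\rho)$, \emph{for every $M$}. We are therefore free to choose $M$ against the adversary. We take a stationary point of the difference between the average weights of the real and the simulated batches. Stationarity says that no direction has more excess weighted second moment than $M$ itself. But $w\cdot Z^TMZ$ is bounded, so the adversary contributes little excess along $M$. It follows that the adversary moves the weighted mean by $O(\sqrt{\eps\rho})$ in every direction. The new error is $O(\gamma\rho+\sqrt{\eps\rho})$, and iteration brings $\rho$ down to $O(\eps)$.

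The method also exploits structure. Call $p$ \emph{$s$-piecewise degree-$d$} if $[n]$ splits into at most $s$ intervals, on each of which $p$ agrees with a polynomial of degree at most $d$. Chen, Li and Moitra \cite{CLM20b} noted that error $O(\eta+\eps/\sqrt k)$ requires $\Omega(sd/\eps^2)$ batches for this class, and asked whether a polynomial-time algorithm can match both bounds. We match the error up to a constant, and the number of batches up to logarithmic factors.

\begin{theorem}\label{thm:structured}
Suppose that $p$ is $s$-piecewise degree-$d$, for known $s,d\le n$. There is a randomized algorithm that, given an $(\eps,\eta)$-corrupted set of $m$ batches from $p$ with $\eps\le2/5$, runs in time $\poly(n,m,k)$ and with probability at least $9/10$ outputs a distribution $\widehat p$ with
\[
\|\widehat p-p\|_1\le C\left(\eta+\frac{\eps}{\sqrt k}+\log^4(2nm)\sqrt{\frac{s(d+1)}{mk}}\right).
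\]
\end{theorem}

If the target is only close to such a distribution, the approximation error is absorbed into $\eta$. We do not know whether the factor $\log^4(2nm)$ can be removed.

Finally, Chhor and Sentenac \cite{CS23} studied the case where $\eta=0$, each clean sample passes through a private channel, and the adversary then adds its batches. A channel is \emph{$\alpha$-locally private} if changing the input changes the probability of each output by a factor of at most $e^\alpha$. Their upper and lower bounds differ by $\sqrt{\log(1/\eps)}$. The following corollary matches their lower bound, which is stated for $\delta=\Theta(e^{-n})$.

\begin{corollary}\label{cor:ldp}
For each $n$ and $\alpha\in(0,1]$ there is an $\alpha$-locally private channel such that, in this setting and for $\eps\le 2/5$, a polynomial-time estimator satisfies, with probability at least $1-\delta$,
\[
\|\widehat p-p\|_1\le \frac{C\sqrt n}{\alpha}\left(\frac{\eps}{\sqrt k}+\sqrt{\frac{n+\log(1/\delta)}{mk}}\right).
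\]
\end{corollary}

\subsubsection*{More Related Work}

The Gaussian result of \cite{DKK18} has been extended to nearly linear time and to regression \cite{DKPP23}, and to sparse estimation \cite{DKKPP24}. Gaussian-shaped weights appear in the stitching step of \cite{DKK18}, where they are used for conditioning.

Several of our tools come from earlier work on batches. Jain and Orlitsky \cite{JO20a} introduced the use of Grothendieck's inequality, following \cite{AN06}, and compared the empirical variance with the variance predicted by the current estimate. Scoring with an unrounded semidefinite solution is from \cite{CLM20b}, and relaxations based on Haar wavelets are from \cite{CLM20a,CLM20b}. Our weak estimator is the filter of \cite{DKK16}, analyzed as in \cite{ZJS22}. Stationary points of other nonconvex objectives were shown to give robust estimators in \cite{CDGS20,ZJS22}.

\subsection{Organization}

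Section~\ref{sec:prelim} fixes notation and states the regularity conditions on the clean batches. Section~\ref{sec:weak} gives two routine subroutines. Section~\ref{sec:improve} proves the improvement theorem, which is the heart of the paper. Section~\ref{sec:full} assembles the algorithm and derives the three results above. The concentration bounds are proved in Appendix~\ref{app:conc}.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive universal constants that may change from line to line. We have not optimized any constants. We count arithmetic operations on reals, including exponentiation and sampling from an explicit distribution. Inputs to convex programs are rounded to polynomially many bits, which the slack in our inequalities absorbs.

\subsection{The Untrusted Batches Model}

Let $\Delta\subset\R^n$ be the set of distributions on $[n]$. We identify a batch $(x_1,\dots,x_k)$ with its histogram $X=\frac1k\sum_j e_{x_j}\in\Delta$. The input is the multiset $S=G\cup A$, where $G$ holds the $(1-\eps)m$ clean batches and $A$ holds the $\eps m$ adversarial ones.

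For a multiset $T$ of batches, $\E_T$ is the average over $T$, taken to be zero if $T$ is empty. For $u\in\Delta$, $\E_u$ is the expectation over a fresh batch from $u$. We put
\[
\overline\E=\frac1{|G|}\sum_i\E_{p_i},\qquad \bar p=\frac1{|G|}\sum_ip_i .
\]

We prove Theorems~\ref{thm:main} and~\ref{thm:structured} together. Throughout, $p$ is $s$-piecewise degree-$d$ and $\ell=s(d+1)$. Every distribution qualifies with $s=n$ and $d=0$, which we call the \emph{unstructured case}. We assume that $n=2^\Lambda$ with $\Lambda\ge1$. This is arranged by padding the domain, which at most doubles $n$ and adds one piece. Any mass that the output places on the padding can be moved back without increasing the error.

\subsection{Test Vectors and Their Relaxation}

Let $\cF$ be the set of vectors $\sum_j\pm\mathbf 1_{I_j}$, where the $I_j$ are at most $\ell$ disjoint intervals. Put $\|v\|_\cF=\max_{f\in\cF}f\cdot v$. Then $\|v\|_\cF\le\|v\|_1$ and $|\cF|\le(3n^2)^\ell$.

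For each of the $n-1$ dyadic intervals $I\subseteq[n]$ of length at least $2$, let $\psi_I$ equal $1$ on the left half of $I$, $-1$ on the right half, and $0$ elsewhere. Write $\|z\|_M=(z^TMz)^{1/2}$, and define
\[
\cK=\Big\{M\succeq0:\ M_{aa}\le1\text{ for all }a,\quad \sum_I\|\psi_I\|_M^2/|I|^2\le2\ell\Lambda\Big\}.
\]
This convex set is bounded and contains every $M$ with $0\preceq M\preceq \mathrm{Id}/n$. Linear functions can be maximized over it to inverse polynomial accuracy in polynomial time \cite{GLS88}.

In the unstructured case $\cF=\{0,\pm1\}^n$, the norm $\|\cdot\|_\cF$ is the $\ell_1$ norm, and the last constraint of $\cK$ is redundant. A reader interested only in Theorem~\ref{thm:main} can ignore the wavelets.

\begin{fact}\label{fact:K}
For $f\in\cF$ we have $ff^T\in\cK$. For $M\in\cK$, $z\in\R^n$ and $u\in\Delta$ we have
\[
\|z\|_M\le\|z\|_1,\qquad \|Mz\|_\infty\le\|z\|_M,\qquad \E_{a\sim u}\|e_a-u\|_M^2\le1 .
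\]
\end{fact}
\begin{proof}
The vector $f$ changes value in at most $2\ell$ places, and each place lies inside at most $\Lambda$ dyadic intervals. For those intervals $|\psi_I\cdot f|\le|I|$, and for all others $\psi_I\cdot f=0$. The three inequalities follow from $\|e_a\|_M\le1$, using respectively the triangle inequality, Cauchy--Schwarz, and the identity $\E\|e_a-u\|_M^2=\E\|e_a\|_M^2-\|u\|_M^2$.
\end{proof}

\subsection{Deterministic Regularity Conditions}

Fix
\[
\gamma=10^{-5},\qquad\sigma=1600/\sqrt k .
\]
Given a center $q\in\Delta$, let $Z=(X-q)/\sigma$. Every batch, clean or not, has $\|Z\|_1\le2/\sigma\le\sqrt k$. Given also $M\in\cK$ and $f\in\cF$, define the weight $w_M=\exp(-\gamma\|Z\|_M^2)$ and the three statistics
\begin{equation}\label{eq:stats}
F_0=w_M\|Z\|_M^2,\qquad F_1=w_M\,(f\cdot Z),\qquad F_2=w_M\,(f\cdot Z)^2 .
\end{equation}

\begin{definition}\label{def:good}
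The set $G$ is \emph{$\theta$-good} if the following hold.
\begin{enumerate}
\item[(i)] For all $M\in\cK$, $\big(\E_G\|X-p\|_M^2\big)^{1/2}\le2\eta+(2+\theta)/\sqrt k$.
\item[(ii)] If $\eta\le\sigma$ and $\theta\le1$, then for all $q\in\Delta$ with $\|q-p\|_1\le\sigma$, all $M\in\cK$ and all $f\in\cF$,
\[
|\E_GF_0-\overline\E F_0|\le\theta,\qquad|\E_GF_1-\overline\E F_1|\le\theta,\qquad\E_GF_2\ge\overline\E F_2-\theta .
\]
\end{enumerate}
A set $R$ of batches is a \emph{$\theta$-reference for $q$} if, with center $q$, we have $|\E_RF_j-\E_qF_j|\le\theta$ for $j=0,1,2$, all $M\in\cK$ and all $f\in\cF$.
\end{definition}

The condition on $\E_GF_2$ is one-sided. This allows us to truncate $F_2$ when we verify it, and so to keep the number of batches linear in $n$. The next two lemmas are proved in Appendix~\ref{app:conc}.

\begin{lemma}\label{lem:good}
The set $G$ is $C\zeta$-good with probability at least $1-\delta$ in each of the following cases:
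\begin{enumerate}
\item[(a)] the unstructured case, with any $\delta\in(0,1)$ and $\zeta=\sqrt{(n+\log(1/\delta))/m}$;
\item[(b)] any $s$ and $d$, with $\delta=1/20$ and $\zeta=\log^4(2nm)\sqrt{\ell/m}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:ref}
Fix $q\in\Delta$ and $\delta\in(0,1)$, and let $u=n+\log(1/\delta)$. With probability at least $1-\delta$, a set of $N$ independent batches from $q$ is a $C(\sqrt{u/N}+ku/N)$-reference for $q$.
\end{lemma}

\section{Obtaining a Weak Estimate}\label{sec:weak}

The two subroutines in this section follow known lines. We include proofs because we need these exact forms.

\subsection{Filtering to Error $O(1/\sqrt k)$}

\begin{lemma}\label{lem:filter}
There is a polynomial-time algorithm $\textsc{Filter}(S,\lambda)$ with the following guarantee. If $\eps\le2/5$ and $\E_G\|X-p\|_M^2\le\lambda^2$ for all $M\in\cK$, then its output $\mu$ satisfies $\|\mu-p\|_\cF\le9\lambda$.
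\end{lemma}

\begin{proof}
Start with a weight $\omega_i=1$ on each batch. Let $\mu$ be the weighted mean, and let $V(M)$ be the weighted average of $\tau_i=\|X_i-\mu\|_M^2$. Find $M\in\cK$ that maximizes $V$ to within $\lambda^2$. If $V(M)\le50\lambda^2$, return $\mu$. Otherwise multiply each $\omega_i$ by $1-\tau_i/\max_{j:\omega_j>0}\tau_j$ and repeat. If no weight remains, return any distribution. Each round sets another weight to zero, so there are at most $m$ rounds.

We claim that $G$ never loses more weight than $A$. Suppose this holds so far, and that $A$ has lost weight $bm$. Then $G$ retains weight at least $(1-\eps-b)m\ge m/5$. The share of the remaining weight held by $A$ is $\beta\le(\eps-b)/(1-2b)\le2/5$.

Let $\mu_G,\mu_A$ be the weighted means of the two parts, and let $V_G(M)$ be the weighted average of $\|X-\mu_G\|_M^2$ over $G$. For every $M\in\cK$,
\begin{equation}\label{eq:filter}
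V_G(M)+\|\mu_G-p\|_M^2\le5\lambda^2,\qquad(1-\beta)\|\mu-\mu_G\|_M^2\le\beta V(M).
\end{equation}
The first bound holds because its left side is the weighted average of $\|X-p\|_M^2$ over $G$. The second follows from $\mu-\mu_G=\beta(\mu_A-\mu_G)$ and $V(M)\ge\beta(1-\beta)\|\mu_A-\mu_G\|_M^2$.

The contribution of $G$ to $V(M)$ is therefore
\[
(1-\beta)\big(V_G(M)+\|\mu-\mu_G\|_M^2\big)\le5\lambda^2+\tfrac25V(M).
\]
This is below $V(M)/2$ whenever $V(M)>50\lambda^2$. So the next update removes more weight from $A$ than from $G$, which proves the claim.

At termination $V(ff^T)\le51\lambda^2$ for all $f\in\cF$. Then \eqref{eq:filter} gives $|f\cdot(\mu-p)|\le(\sqrt{34}+\sqrt5)\lambda\le9\lambda$.
\end{proof}

\subsection{Rounding to a Distribution}

The next lemma converts accuracy in $\|\cdot\|_\cF$ into accuracy in $\ell_1$. It is a simple version of the fitting procedures of \cite{CDSS14,ADLS17}. In the unstructured case one could just project onto $\Delta$.

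\begin{lemma}\label{lem:round}
There is a polynomial-time algorithm $\textsc{Round}(y,t)$ that maps $y\in\R^n$ and $t>0$ to a distribution $q$. If $\|y-p\|_\cF\le t$, then $\|q-p\|_1\le20t$.
\end{lemma}

\begin{proof}
For an interval $I$, let $\|v\|_{(I)}$ be the maximum of $\sum_J|\sum_{a\in J}v_a|$ over families of at most $d+1$ disjoint subintervals $J$ of $I$. This seminorm is monotone in $I$. Its sum over any $s$ disjoint intervals is at most $\|v\|_\cF$.

The \emph{cost} of $I$ is the minimum of $\|y-\pi\|_{(I)}$ over polynomials $\pi$ of degree at most $d$. This is a linear program whose separation oracle is a dynamic program. Single points have cost $0$. Partition $[n]$ from left to right into $I_1,\dots,I_b$, each time taking the longest interval of cost at most $t/s$. Let $g$ agree with an optimal polynomial on each $I_j$. Return a distribution $q$ closest to $g$ in $\ell_1$.

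For odd $j<b$, extend $I_j$ by the next point. This gives $\lfloor b/2\rfloor$ disjoint intervals, each of cost more than $t/s$. Fewer than $s$ of them meet two pieces of $p$. Each of the others has $\|y-p\|_{(I)}>t/s$, so there are fewer than $s$ of those as well. Hence $b\le4s$.

The common refinement of our partition and that of $p$ thus has at most $5s$ intervals. On each of them $g-p$ changes sign at most $d$ times. Summing over the refinement,
\[
\|g-p\|_1=\sum_I\|g-p\|_{(I)}\le\sum_I\big(t/s+\|y-p\|_{(I)}\big)\le10t .
\]
Finally $\|q-g\|_1\le\|p-g\|_1$, so $\|q-p\|_1\le20t$.
\end{proof}

\section{Improving an Estimate}\label{sec:improve}

In this section we fix a distribution $q$, which is the center in \eqref{eq:stats}, and a radius $0<r\le\sigma$. We write $\rho=r/\sigma$. Our goal is the following theorem.

\begin{theorem}\label{thm:improve}
The algorithm $\textsc{Improve}(S,R,q,r)$ always runs in time $\poly(n,k,m,|R|,1/\rho)$. Suppose that $G$ is $\theta$-good, that $R$ is a $\theta$-reference for $q$, and that
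\[
\|q-p\|_1\le r,\qquad\eta\le r/100,\qquad\theta\le10^{-3}\rho,\qquad\eps\le10^{-7}\rho .
\]
Then its output $y$ satisfies $\|y-p\|_\cF\le r/50$.
\end{theorem}

The algorithm is Algorithm~\ref{alg:improve}. It works with the excess weighted second moment
\[
D(M)=\E_S[w_MZZ^T]-\E_R[w_MZZ^T].
\]

\begin{algorithm}[htb]
\begin{algorithmic}[1]
\Function{Improve}{$S,R,q,r$}
\State $M\gets0$ and $\tau\gets\rho/(2k^2)$
\Loop
\State Find $M'\in\cK$ that maximizes $\langle D(M),M'\rangle$ to within $\rho/2$.
\If{$\langle D(M),M'-M\rangle\le\rho/2$}
\State \Return $y=q+\sigma\big(\E_S[w_MZ]-\E_R[w_MZ]\big)$
\EndIf
\State $M\gets M+\tau(M'-M)$
\EndLoop
\EndFunction
\end{algorithmic}
\caption{Improving an estimate by comparison with simulated batches}
\label{alg:improve}
\end{algorithm}

\subsection{The Effect of the Weights on Clean Batches}

We first compare batches from two nearby distributions. Their laws may be far apart in total variation. But a single sample moves $Z$ by only $O(1/\sqrt k)$, so smooth statistics have similar expectations.

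Call a random vector $U$ \emph{tame} if $\E\|U\|_M^2\le18$ for every $M\in\cK$. In particular, a tame vector has $\E(f\cdot U)^2\le18$ for every $f\in\cF$.

\begin{lemma}\label{lem:swap}
Let $u\in\Delta$ satisfy $\|u-q\|_1\le2r$. Let $F:\R^n\to\R$ be continuously differentiable, with $\E\|\nabla F(U)\|_\infty\le L$ for every tame $U$. Then $|\E_uF(Z)-\E_qF(Z)|\le4L\rho$.
\end{lemma}

\begin{proof}
Put $v_a=(e_a-q)/(k\sigma)$, so that $Z=\sum_{j=1}^kv_{x_j}$ and $\|v_a\|_1\le2/(k\sigma)\le2$. Change the law of $x_1,\dots,x_k$ from $q$ to $u$, one sample at a time. Let $W_j=\sum_{i\ne j}v_{x_i}$, where the $x_i$ are independent, with law $u$ for $i<j$ and law $q$ for $i>j$. Since $\sum_a(u_a-q_a)=0$, the $j$th step changes the expectation of $F$ by
\begin{equation}\label{eq:step}
\sum_a(u_a-q_a)\,\E\big[F(W_j+v_a)-F(W_j)\big]=\sum_a(u_a-q_a)\int_0^1\E\big[v_a\cdot\nabla F(W_j+tv_a)\big]\,dt .
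\end{equation}
By independence and Fact~\ref{fact:K}, every $M\in\cK$ satisfies
\[
\E\|W_j\|_M^2\le\|\E W_j\|_1^2+\frac{k}{(k\sigma)^2}\le4\rho^2+1\le5 .
\]
As $(\sqrt5+2)^2<18$, each vector $W_j+tv_a$ is tame. So \eqref{eq:step} has absolute value at most $2r\cdot\frac2{k\sigma}\cdot L=4L\rho/k$. Sum over $j$.
\end{proof}

\begin{corollary}\label{cor:swap}
Let $u\in\Delta$ satisfy $\|u-q\|_1\le2r$. For all $M\in\cK$ and $f\in\cF$,
\[
|\E_uF_0-\E_qF_0|\le36\rho,\qquad|\E_uF_2-\E_qF_2|\le36\rho,
\]
and
\[
\Big|\E_uF_1-\E_qF_1-\frac{f\cdot(u-q)}{\sigma}\Big|\le216\gamma\rho .
\]
\end{corollary}

\begin{proof}
View $w=w_M$ and the $F_j$ as functions of $z\in\R^n$. By Fact~\ref{fact:K},
\[
\|\nabla w\|_\infty\le2\gamma\|z\|_M\,e^{-\gamma\|z\|_M^2}\le\sqrt\gamma .
\]
The function $t\mapsto te^{-\gamma t}$ is $1$-Lipschitz on $[0,\infty)$. Hence
\[
\|\nabla F_0\|_\infty\le2\|z\|_M,\qquad\|\nabla F_2\|_\infty\le2|f\cdot z|+\sqrt\gamma\,(f\cdot z)^2 .
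\]
At a tame vector both bounds have expectation at most $2\sqrt{18}+18\sqrt\gamma\le9$. Lemma~\ref{lem:swap} gives the first two claims.

For the third, write $F_1=f\cdot z-F$ with $F=(1-w)(f\cdot z)$. The linear part contributes exactly $f\cdot(u-q)/\sigma$. Since $1-w\le\gamma\|z\|_M^2$,
\[
\|\nabla F\|_\infty\le\gamma\|z\|_M^2+2\gamma\|z\|_M|f\cdot z| .
\]
At a tame vector this has expectation at most $54\gamma$. Apply Lemma~\ref{lem:swap} to $F$.
\end{proof}

\subsection{Finding the Weights}

The loop in Algorithm~\ref{alg:improve} is the Frank--Wolfe method applied to
\[
\Phi(M)=\E_S[w_M]-\E_R[w_M].
\]
This function need not be convex. We only need an approximate stationary point, which the usual descent argument supplies (see, e.g., \cite{Lac16}).

\begin{lemma}\label{lem:fw}
The loop makes at most $16k^2/(\gamma\rho^2)$ updates. The final matrix $M$ lies in $\cK$, and for every $f\in\cF$ it satisfies
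\begin{equation}\label{eq:stationary}
\E_SF_2-\E_RF_2\le\E_SF_0-\E_RF_0+\rho .
\end{equation}
\end{lemma}

\begin{proof}
The iterates stay in $\cK$ by convexity. Consider an update, and let $\varphi(t)=\Phi(M+t(M'-M))$ for $t\in[0,1]$. Then
\[
\varphi'(0)=-\gamma\langle D(M),M'-M\rangle\le-\gamma\rho/2 .
\]
Every batch has $|Z^T(M'-M)Z|\le\|Z\|_1^2\le k$, so $\varphi''\le\gamma^2k^2$. The update therefore decreases $\Phi$ by at least
\[
\frac{\gamma\rho\tau}2-\frac{\gamma^2k^2\tau^2}2\ge\frac{\gamma\rho^2}{8k^2}.
\]
Since $|\Phi|\le1$, the bound on the number of updates follows.

At termination, $\langle D(M),M''\rangle\le\langle D(M),M\rangle+\rho$ for all $M''\in\cK$. Taking $M''=ff^T$ gives \eqref{eq:stationary}.
\end{proof}

\subsection{Proof of the Improvement Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:improve}]
The running time follows from Lemma~\ref{lem:fw}. Let $M$ be the final matrix, fix $f\in\cF$, and put $b=f\cdot(\bar p-q)/\sigma$.

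Each $p_i$ has $\|p_i-q\|_1\le2r$, and so $|b|\le2$. Average Corollary~\ref{cor:swap} over $u=p_i$, and combine the result with Definition~\ref{def:good}. This gives
\begin{align}
\E_GF_0-\E_RF_0&\le36\rho+2\theta,\label{eq:c0}\\
\E_GF_2-\E_RF_2&\ge-36\rho-2\theta,\label{eq:c2}\\
|\E_GF_1-\E_RF_1-b|&\le216\gamma\rho+2\theta.\label{eq:c1}
\end{align}
Also $\E_q(f\cdot Z)^2\le1/(k\sigma^2)\le1$, so $\E_RF_2\le2$ and $|\E_RF_1|\le2$. For every statistic $F$ we have
\begin{equation}\label{eq:split}
\E_SF-\E_RF=(1-\eps)(\E_GF-\E_RF)+\eps\,\E_AF-\eps\,\E_RF .
\end{equation}

We first bound the weighted second moment of the adversarial batches. Every batch has $0\le F_0\le1/\gamma$. So \eqref{eq:split}, \eqref{eq:c0} and \eqref{eq:c2} give
\begin{align*}
\E_SF_0-\E_RF_0&\le36\rho+2\theta+\eps/\gamma,\\
\E_SF_2-\E_RF_2&\ge\eps\,\E_AF_2-36\rho-2\theta-2\eps .
\end{align*}
Substituting both into \eqref{eq:stationary} yields
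\begin{equation}\label{eq:bad2}
\eps\,\E_AF_2\le73\rho+4\theta+(2+1/\gamma)\eps\le74\rho .
\end{equation}

Next we bound their weighted mean. Since $w_M\le1$, we have $F_1^2\le F_2$. By Cauchy--Schwarz and \eqref{eq:bad2},
\begin{equation}\label{eq:bad1}
\eps\,|\E_AF_1|\le\sqrt{\eps}\,\sqrt{\eps\,\E_AF_2}\le\sqrt{74\eps\rho}\le0.003\rho .
\end{equation}

Finally, the definition of $y$ gives $f\cdot(y-\bar p)/\sigma=\E_SF_1-\E_RF_1-b$. By \eqref{eq:split}, \eqref{eq:c1} and \eqref{eq:bad1},
\[
\frac{|f\cdot(y-\bar p)|}{\sigma}\le216\gamma\rho+2\theta+\eps|b|+0.003\rho+\eps|\E_RF_1|\le0.0072\rho+4\eps\le\frac{\rho}{100}.
\]
This holds for all $f\in\cF$, so $\|y-\bar p\|_\cF\le r/100$. Since $\|\bar p-p\|_1\le\eta\le r/100$, the theorem follows.
\end{proof}

\begin{remark}
The proof uses the fact that all of $G$ is present in $S$. An adversary that could delete the most extreme $\eps$-fraction of the clean batches could shift the left sides of \eqref{eq:c2} and \eqref{eq:c1} by order $\eps\log(1/\eps)$ and $\eps\sqrt{\log(1/\eps)}$, respectively.
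\end{remark}

\section{The General Algorithm}\label{sec:full}

\subsection{Iterating the Improvement}

Algorithm~\ref{alg:full} tries to halve the error in each round. It filters while the radius exceeds $\sigma$, and calls \textsc{Improve} afterwards. It does not know at which radius the guarantees stop applying, so it selects among its iterates by Lepski's rule \cite{Lep91}.

\begin{algorithm}[htb]
\begin{algorithmic}[1]
\Function{LearnFromBatches}{$S$}
\State Let $J=\lceil\log_2(2\sqrt{mk})\rceil$, let $r_j=2^{1-j}$, and let $q_0$ be uniform.
\For{$j=1,\dots,J$}
\State $r\gets r_{j-1}$
\If{$r>\sigma$}
\State $y\gets\textsc{Filter}(S,r/400)$
\Else
\State Simulate a set $R$ of $nJkm$ fresh batches from $q_{j-1}$.
\State $y\gets\textsc{Improve}(S,R,q_{j-1},r)$
\EndIf
\State $q_j\gets\textsc{Round}(y,r/40)$
\EndFor
\State \Return $q_j$ for the largest $j$ such that $\|q_j-q_i\|_1\le2r_i$ for all $i\le j$
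\EndFunction
\end{algorithmic}
\caption{Learning from untrusted batches}
\label{alg:full}
\end{algorithm}

\begin{theorem}\label{thm:full}
Algorithm~\ref{alg:full} runs in time $\poly(n,m,k)$. Suppose that $\eps\le2/5$ and that $G$ is $\theta$-good, where $\theta\ge C_0\sqrt{(1+\log(1/\delta))/m}$ for a sufficiently large constant $C_0$. Then, with probability at least $1-\delta$ over the simulations, the output satisfies
\[
\|\widehat p-p\|_1\le C\big(\eta+(\eps+\theta)/\sqrt k\big).
\]
\end{theorem}

\begin{proof}
Every round has $r\ge1/\sqrt{mk}$, so each subroutine takes polynomial time.

Suppose first that $\theta\le1$. Apply Lemma~\ref{lem:ref} in each round, conditionally on the past, with failure probability $\delta/J$. Here $u=n+\log(J/\delta)\le nJ(1+\log(1/\delta))$, so $u/|R|\le\theta^2/(C_0^2k)$. Thus, with probability at least $1-\delta$, every simulated set is a $\theta$-reference for its center. We condition on this event. If $\theta>1$, the argument below does not use \textsc{Improve}.

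Let $r_*=C_1(\eta+(\eps+\theta)/\sqrt k)$ for a large constant $C_1$. If $r_*>2$ there is nothing to prove. Otherwise let $j_*\le J$ be the largest index with $r_{j_*}\ge r_*$. Since $r_J\le1/\sqrt{mk}\le r_*$, we have $r_{j_*}\le2r_*$.

We show by induction that $\|q_j-p\|_1\le r_j$ for all $j\le j_*$. This is trivial for $j=0$. Consider a round $1\le j\le j_*$, in which $r=r_{j-1}\ge r_*$.
\begin{itemize}
\item If $r>\sigma$, then $r/800\ge2/\sqrt k$. Also $r/800\ge2\eta+\theta/\sqrt k$ by the choice of $C_1$. By Definition~\ref{def:good}(i), Lemma~\ref{lem:filter} applies with $\lambda=r/400$, and $\|y-p\|_\cF\le9r/400$.
\item If $r\le\sigma$, then $1\ge\rho\ge C_1(\eps+\theta)/1600$ and $\eta\le r/C_1$. Theorem~\ref{thm:improve} applies, and $\|y-p\|_\cF\le r/50$.
\end{itemize}
In both cases $\|y-p\|_\cF\le r/40$, so Lemma~\ref{lem:round} gives $\|q_j-p\|_1\le r/2=r_j$.

It follows that $j_*$ passes the final test. The selected index is therefore at least $j_*$, and $\|\widehat p-q_{j_*}\|_1\le2r_{j_*}$. Hence $\|\widehat p-p\|_1\le3r_{j_*}\le6r_*$.
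\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:structured}]
Goodness depends only on the clean batches, and it is preserved when $\theta$ increases. For Theorem~\ref{thm:main}, combine Lemma~\ref{lem:good}(a) with Theorem~\ref{thm:full}, using failure probability $\delta/2$ in each. For Theorem~\ref{thm:structured}, combine Lemma~\ref{lem:good}(b) with Theorem~\ref{thm:full}, using failure probability $1/20$ in each.
\end{proof}

\subsection{An Extension, with Local Privacy}

We use randomized response on a random sign, as in \cite{BS15,CSU21}.

\begin{proof}[Proof of Corollary~\ref{cor:ldp}]
Fix $H\in\{\pm1\}^{N\times n}$, with $N=O(n)$, such that $\|Hv\|_1\ge N\|v\|_2/2$ for all $v\in\R^n$. A uniformly random matrix has this property with probability $0.99$ when $N/n$ is a large constant. Indeed, Khintchine's inequality gives $\E\|Hv\|_1\ge N/\sqrt2$ for unit vectors $v$. Symmetrization and contraction (Fact~\ref{fact:tools} below) give
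\[
\E\sup_{\|v\|_2=1}\big|\|Hv\|_1-\E\|Hv\|_1\big|\le4\sqrt{nN}.
\]

On input $a\in[n]$, the channel $W$ outputs $(j,b)\in[N]\times\{\pm1\}$ with probability $(1+b\alpha H_{ja}/3)/(2N)$. It is $\alpha$-locally private, since $(1+\alpha/3)/(1-\alpha/3)\le1+\alpha$. For $u,u'\in\Delta$, the output distributions satisfy
\[
\|Wu-Wu'\|_1=\frac{\alpha}{3N}\|H(u-u')\|_1\ge\frac{\alpha}{6\sqrt n}\|u-u'\|_1 .
\]
The observed data are an $(\eps,0)$-corrupted set of batches from $Wp$, on an alphabet of size $O(n)$. Let $y$ be the estimate of $Wp$ from Theorem~\ref{thm:main}, and let $\widehat p\in\Delta$ minimize $\|W\widehat p-y\|_1$. Then $\|\widehat p-p\|_1\le(12\sqrt n/\alpha)\|y-Wp\|_1$.
\end{proof}

\appendix

\section{Omitted Proofs from Section~\ref{sec:prelim}}\label{app:conc}

Besides the scalar inequalities of Hoeffding, Bernstein and McDiarmid, we use the following results. Throughout, $\xi_1,\xi_2,\dots$ are independent uniform signs, and $\|\cdot\|$ is the operator norm.

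\begin{fact}\label{fact:tools}
Let $\Psi:[0,\infty)\to[0,\infty)$ be convex and increasing.
\begin{enumerate}
\item \emph{(Symmetrization \cite[Lemma 6.3]{LT91}.)} For independent $Y_i$ and a uniformly bounded class of functions $g$,
\[
\E\,\Psi\Big(\sup_g\Big|\sum_i\big(g(Y_i)-\E g(Y_i)\big)\Big|\Big)\le\E\,\Psi\Big(2\sup_g\Big|\sum_i\xi_ig(Y_i)\Big|\Big).
\]
\item \emph{(Contraction \cite[Theorem 4.12]{LT91}.)} For bounded $\mathcal T\subset\R^N$ and $1$-Lipschitz $\phi_i$ with $\phi_i(0)=0$,
\[
\E\,\Psi\Big(\sup_{t\in\mathcal T}\Big|\sum_i\xi_i\phi_i(t_i)\Big|\Big)\le\E\,\Psi\Big(2\sup_{t\in\mathcal T}\Big|\sum_i\xi_it_i\Big|\Big).
\]
\item \emph{(Grothendieck's inequality; see \cite{AN06}.)} If $M\succeq0$ has diagonal at most $1$, then every real matrix $H$ satisfies $|\langle M,H\rangle|\le2\max_{g,g'}g^THg'$, where $g,g'$ range over sign vectors.
\item \emph{(\cite[Theorem 4.1.1]{Tro15}.)} For fixed symmetric $n\times n$ matrices $H_i$, we have $\E\|\sum_i\xi_iH_i\|\le\sqrt{2\log(2n)}\,\|\sum_iH_i^2\|^{1/2}$.
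\end{enumerate}
\end{fact}

\subsection{Two Uniform Deviation Bounds}

Let $X_1,\dots,X_N$ be independent batches from arbitrary distributions $p_1,\dots,p_N$. Let $\sigma'\ge1/\sqrt k$. Let $\mu_1,\dots,\mu_N$ be fixed vectors, each with coordinate sum zero and $\|\mu_i\|_1\le1$. Put
\[
Y_i=\mu_i+(X_i-p_i)/\sigma'.
\]
By Hoeffding's inequality, for all $g\in[-1,1]^n$ and $t\ge0$,
\begin{equation}\label{eq:subg}
\Pr\big[|g\cdot Y_i|>1+t\big]\le2e^{-t^2/2}.
\end{equation}

For $B\ge1$, a \emph{$B$-multiplier} is a fixed function $\chi:\R^n\to\R$ such that, for some $f\in\cF$, we always have $|\chi(Y_i)|\le\min\{B,1+(f\cdot Y_i)^2\}$. Write $\chi_i=\chi(Y_i)$. By \eqref{eq:subg}, $\E\chi_i^4\le C$.

Let $h$ be one of the functions $t$, $te^{-\gamma t}$ and $e^{-\gamma t}$. All three are $1$-Lipschitz on $[0,\infty)$. Define
\[
\Dev(\chi,h)=\sup_{M\in\cK,\ \|v\|_1\le1}\Big|\frac1N\sum_i\Big(\chi_i\,h(\|Y_i+v\|_M^2)-\E\big[\chi_i\,h(\|Y_i+v\|_M^2)\big]\Big)\Big| .
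\]

\begin{lemma}\label{lem:dev}
Let $\chi$ be a $B$-multiplier.
\begin{enumerate}
\item[(a)] For $u\ge n$, with probability at least $1-e^{-u}$, we have $\Dev(\chi,h)\le C\big(\sqrt{u/N}+Bu/N\big)$.
\item[(b)] With $\Gamma=\ell\Lambda\log(2N)$, we have $\E\Dev(\chi,h)\le CB\Lambda^2\big(\sqrt{\Gamma/N}+\Gamma/N\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constant $h(0)$ contributes at most $|\frac1N\sum_i(\chi_i-\E\chi_i)|$. This obeys the bound in (a) by Bernstein's inequality, and its expectation is at most $C/\sqrt N$. We may therefore replace $h$ by $h-h(0)$.

Apply symmetrization. Then condition on the $Y_i$ and apply contraction, with $t_i=\chi_i\|Y_i+v\|_M^2$ and $\phi_i(t)=\chi_ih(|t/\chi_i|)$, taking $\phi_i=0$ if $\chi_i=0$. We obtain
\begin{equation}\label{eq:contract}
\E\,\Psi\big(N\Dev(\chi,h)\big)\le\E\,\Psi(4Q),\qquad\text{where } Q=\sup_{M,v}\Big|\sum_i\xi_i\chi_i\|Y_i+v\|_M^2\Big| .
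\end{equation}

\emph{Part (a).} Let $\widetilde Y_i=(Y_i,1)\in\R^{n+1}$. Then $\|Y_i+v\|_M^2=\widetilde Y_i^T\widetilde M\widetilde Y_i$, where $\widetilde M=[\mathrm{Id}\ \ v]^TM[\mathrm{Id}\ \ v]$. This matrix is positive semidefinite with diagonal at most $1$. By Grothendieck's inequality,
\[
Q\le2\max_{g,g'\in\{\pm1\}^{n+1}}\sum_i\xi_i\chi_i(g\cdot\widetilde Y_i)(g'\cdot\widetilde Y_i).
\]
Fix $g,g'$, and put $P_i=(g\cdot\widetilde Y_i)(g'\cdot\widetilde Y_i)$. By \eqref{eq:subg}, there is a constant $c>0$ with $\E[P_i^4e^{16c|P_i|}]\le C$. For $0<\lambda\le c/B$, the inequality $\cosh x\le1+\frac12x^2e^{|x|}$ and Cauchy--Schwarz give
\[
\E\,e^{8\lambda\xi_i\chi_iP_i}\le1+32\lambda^2\,(\E\chi_i^4)^{1/2}\big(\E[P_i^4e^{16c|P_i|}]\big)^{1/2}\le e^{C\lambda^2}.
\]
Take $\Psi(x)=e^{\lambda x}$ in \eqref{eq:contract} and sum over $g,g'$. This yields $\E\,e^{\lambda N\Dev(\chi,h)}\le4^{n+1}e^{CN\lambda^2}$.

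With $\lambda=\min\{\sqrt{u/N},c/B\}$, the right side is at most $e^{Cu}$. By Markov's inequality, $\Dev(\chi,h)\le Cu/(\lambda N)$ with probability at least $1-e^{-u}$. This proves (a).

\emph{Part (b).} We rescale the wavelet coordinates according to the unknown distributions. The rescaling is used only in the analysis. Let $\nu=\frac1N\sum_i(p_i+|\mu_i|)$, with coordinatewise absolute values. This is a measure on $[n]$ of total mass at most $2$. Put $\kappa_I=\nu(I)+1/\ell$, and define the linear map $U:\R^n\to\R^{n-1}$ by $(Uz)_I=\psi_I\cdot z/\sqrt{\kappa_I}$. Let $U'$ be the matrix with columns $\sqrt{\kappa_I}\,\psi_I/|I|$. The $\psi_I$ are an orthogonal basis for the vectors with coordinate sum zero, so $Y_i=U'UY_i$.

Let $V_i=(UY_i,1)\in\R^n$. Then $\|Y_i+v\|_M^2=V_i^T\widetilde MV_i$, where now $\widetilde M=[U'\ \ v]^TM[U'\ \ v]\succeq0$. Since $\|\psi_I\|_M\le|I|$ and $M\in\cK$,
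\[
\tr\widetilde M\le\sum_I\nu(I)+\frac1\ell\sum_I\frac{\|\psi_I\|_M^2}{|I|^2}+1\le5\Lambda .
\]
Therefore
\begin{equation}\label{eq:Qop}
Q\le5\Lambda\,\Big\|\sum_i\xi_i\chi_iV_iV_i^T\Big\| .
\end{equation}

We need two bounds on the $V_i$. Each $a\in[n]$ lies in exactly $\Lambda$ of the intervals $I$, so $\|Ue_a\|_2^2\le\ell\Lambda$. It follows that $\E\|UY_i\|_2\le2\sqrt{\ell\Lambda}$, and that changing one of the $k$ samples changes $\|UY_i\|_2$ by at most $2\sqrt{\ell\Lambda/k}$. McDiarmid's inequality and a union bound give
\begin{equation}\label{eq:maxV}
\E\max_i\|V_i\|_2^2\le C\Gamma .
\end{equation}
Next, let $g$ be a unit vector. Split $\E(g\cdot UY_i)^2$ into the squared mean and the variance, and use Cauchy--Schwarz on the former. This gives $\E(g\cdot UY_i)^2\le\sum_a(|\mu_i(a)|+p_i(a))(g\cdot Ue_a)^2$. Hence
\[
\frac1N\sum_i\E(g\cdot UY_i)^2\le\sum_a\nu_a\,\Lambda\sum_{I\ni a}\frac{g_I^2}{\kappa_I}\le\Lambda ,
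\]
and so $\|\sum_i\E V_iV_i^T\|\le2\Lambda N$.

We finish with Rudelson's argument \cite{Rud99}. Let $\Omega=\E\|\sum_iV_iV_i^T\|$. By Fact~\ref{fact:tools}(4), Cauchy--Schwarz and \eqref{eq:maxV},
\begin{equation}\label{eq:rud}
\E\Big\|\sum_i\xi_i\chi_iV_iV_i^T\Big\|\le CB\sqrt\Lambda\;\E\Big[\max_i\|V_i\|_2\,\Big\|\sum_iV_iV_i^T\Big\|^{1/2}\Big]\le CB\sqrt{\Lambda\Gamma\Omega}.
\end{equation}
Symmetrization and the case $\chi=1$ give $\Omega\le2\Lambda N+C\sqrt{\Lambda\Gamma\Omega}$, so $\Omega\le C\Lambda(N+\Gamma)$. Combining \eqref{eq:contract} for $\Psi(x)=x$ with \eqref{eq:Qop} and \eqref{eq:rud} proves (b).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:good}}

Let $N=|G|$, so that $3m/5\le N\le m$. Let $u=\log(12|\cF|/\delta)$. In case (a) we have $n\le u\le C\zeta^2N$. In case (b) we have $u\le C\ell\Lambda$.

\paragraph{Condition (i).}
Take $\sigma'=1/\sqrt k$, $\mu_i=0$, $\chi=1$ and $h(t)=t$. With probability at least $1-\delta/2$ we have $\Dev(\chi,h)\le C(\zeta+\zeta^2)$. In case (a) this is Lemma~\ref{lem:dev}(a). In case (b) it follows from Lemma~\ref{lem:dev}(b) and Markov's inequality.

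By Fact~\ref{fact:K}, $\E\|Y_i\|_M^2\le1$. Hence $\frac1N\sum_i\|Y_i\|_M^2\le2+C\zeta^2$ for all $M\in\cK$. Since $X_i-p=(p_i-p)+Y_i/\sqrt k$,
\[
\E_G\|X-p\|_M^2\le2\eta^2+(4+C\zeta^2)/k .
\]
This gives (i) with $\theta=C\zeta$.

\paragraph{Condition (ii).}
We may assume that $\eta\le\sigma$ and $\zeta\le1$. Take $\sigma'=\sigma$ and $\mu_i=(p_i-p)/\sigma$, so that $Y=(X-p)/\sigma$. For each center $q$ allowed in (ii) we have $Z=Y+v$, where $v=(p-q)/\sigma$ and $\|v\|_1\le1$.

Let $T=1+2\sqrt{\log(e/\zeta)}$. For $f\in\cF$, write $y=f\cdot Y$, and let $\bar y$ be $y$ clipped to $[-T,T]$. By \eqref{eq:subg}, $\Pr[|y|>T]\le\zeta^2$ for each clean batch. By Cauchy--Schwarz,
\begin{equation}\label{eq:tail}
\overline\E|y-\bar y|\le C\zeta,\qquad\overline\E[y^2-\bar y^2]\le C\zeta .
\end{equation}

We claim that each of the following bounds fails with probability at most $e^{-u}$:
\begin{equation}\label{eq:events}
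\Dev(1,te^{-\gamma t})\le C\zeta,\qquad\Dev(\chi,e^{-\gamma t})\le C\zeta\ \text{ for }\chi\in\{1,\bar y,\bar y^2\},\qquad\E_G|y-\bar y|\le C\zeta .
\end{equation}
The last follows from \eqref{eq:tail} and Hoeffding's inequality for the sub-Gaussian variables $|y-\bar y|$. For the others, each $\chi$ is a $B$-multiplier with $B=T^2\le C\log(e/\zeta)$.
\begin{itemize}
\item In case (a), Lemma~\ref{lem:dev}(a) gives the bound $C(\zeta+\zeta^2\log(e/\zeta))\le C\zeta$.
\item In case (b), we have $B\le C\log(2nm)$, so Lemma~\ref{lem:dev}(b) gives $\E\Dev\le C\zeta$. Both choices of $h$ are bounded by $1/\gamma$, so one batch changes $\Dev$ by at most $2B/(\gamma N)$. By McDiarmid's inequality, $\Dev$ exceeds its mean by more than $CB\sqrt{u/N}\le C\zeta$ with probability at most $e^{-u}$.
\end{itemize}
There are at most $5|\cF|$ such events. So with probability at least $1-\delta/2$, \eqref{eq:events} holds for all $f\in\cF$.

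Assume this, and write $w=w_M$. The first bound in \eqref{eq:events} is the required bound on $F_0$. Since $0\le w\le1$ and $y^2\ge\bar y^2$, the remaining bounds and \eqref{eq:tail} give, for all $M$, $q$ and $f$,
\[
|\E_G[w]-\overline\E[w]|\le C\zeta,\qquad|\E_G[wy]-\overline\E[wy]|\le C\zeta,\qquad\E_G[wy^2]\ge\overline\E[wy^2]-C\zeta .
\]
Finally, let $b=f\cdot v\in[-1,1]$. Then $F_1=wy+bw$ and $F_2=wy^2+2bwy+b^2w$, so the bounds on $F_1$ and $F_2$ follow. \qed

\subsection{Proof of Lemma~\ref{lem:ref}}

Take $p_i=q$, $\mu_i=0$ and $\sigma'=\sigma$, so that $Y=Z$. Since $\|Z\|_1\le\sqrt k$, the functions $1$, $f\cdot Z$ and $(f\cdot Z)^2$ are $k$-multipliers. The deviations of $F_0$, $F_1$ and $F_2$ are at most
\[
\Dev(1,te^{-\gamma t}),\qquad\Dev(f\cdot Z,e^{-\gamma t}),\qquad\Dev((f\cdot Z)^2,e^{-\gamma t}),
\]
respectively. Apply Lemma~\ref{lem:dev}(a) with $3u$ in place of $u$, and take a union bound over these three quantities and the at most $3^n$ vectors $f\in\cF$. \qed

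\end{document}
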